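\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[description]{labelindent=\parindent,itemsep=.2em}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\disc}{disc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\uu}{\mathfrak{u}}
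\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}

\begin{document}
\title{Polynomial time algorithms for orbit problems of solvable groups and groups of bounded semisimple rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"urgisser, Do\u{g}an, Makam, Walter and Wigderson proved that orbit equality, orbit closure intersection and orbit closure containment are decidable in polynomial time for representations of tori. We determine how much of this theorem holds for connected solvable groups. Orbit equality is decidable in deterministic polynomial time for all of them, and orbit closure intersection for all nilpotent ones. The remaining cases are NP-hard: containment already for commutative groups, and intersection already for metabelian groups.

The algorithms extend beyond the solvable case. Orbit equality is in polynomial time for all connected linear algebraic groups of bounded semisimple rank, and so is orbit closure intersection when the unipotent radical is a direct factor. The group is part of the input, and its radical is unrestricted. The main difficulty is the growth of intermediate numbers. We control it with Siegel's lemma, lattice reduction, and a new degree bound: every orbit of a unipotent group in $\CC^n$ is defined by equations of degree at most $2n^3$.
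\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Here are two questions about polynomials.
\begin{enumerate}
\item Given two cubic forms in many variables, can one be turned into the other by an invertible triangular change of variables?
\item Given two matrices of binary forms, can one be turned into the other by an invertible linear substitution in the two variables, followed by a rescaling of rows and columns?
\end{enumerate}
Each asks whether two vectors lie in the same orbit of a non-commutative group of large dimension. We will see that both can be answered in polynomial time, as can the same question for any other representation of these groups.

We review the background in \S\ref{subsec:orbit}, state the results in \S\ref{subsec:results}, explain the ideas in \S\ref{subsec:ideas}, and describe the layout of the paper in \S\ref{subsec:org}.

\subsection{Orbit problems}\label{subsec:orbit}
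Let $G\subseteq\GL_n(\CC)$ be an algebraic group, and write $O_v=Gv$ for the orbit of $v\in\CC^n$.

\begin{problem}\label{prob:main}
Given $G$ and $v,w\in\CC^n$:
\begin{enumerate}
\item \textbf{Orbit equality:} is $O_v=O_w$?
\item \textbf{Orbit closure intersection:} is $\overline{O_v}\cap\overline{O_w}\neq\emptyset$?
\item \textbf{Orbit closure containment:} is $w\in\overline{O_v}$?
\end{enumerate}
\end{problem}

Our starting point is the theorem of B\"urgisser, Do\u{g}an, Makam, Walter and Wigderson \cite[Theorem~1.2]{BDMWW}, which solves all three problems in polynomial time when $G$ is a torus. The same authors later studied robust versions for tori \cite{robust}. To our knowledge, tori have remained the only groups of unbounded dimension for which polynomial time algorithms were known in all representations.

Efficient algorithms exist for particular representations of other groups, notably simultaneous conjugation and the left-right action \cite{FS,AGLOW,DM}. There are also results for groups of constant dimension. Kadish \cite{Kadish} separates the orbits of a fixed group with polynomially many arithmetic operations, and Mulmuley \cite{Mul} treats orbit closure intersection for $\SL_m$ with $m$ constant. For unrestricted reductive groups, the first two problems are at least as hard as graph isomorphism \cite{GQ,LW}, and the third is NP-hard \cite{BILPS}.

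For solvable groups there is a classical method, which follows an invariant flag and normalizes one coordinate at a time. It underlies the parametrization of unipotent orbits in \cite{Puk}, the orbit classification algorithm of B\"urgstein and Hesselink \cite{BH}, and Lapid's recent test for open orbits \cite{Lapid}. Kemper \cite{Kemper} computes quotients by connected solvable groups. We know of no polynomial bound on the bit complexity of orbit equality in this literature, even for unipotent groups. For the related conjugacy problem in discrete nilpotent groups, the efficient algorithms of \cite{MMNV} fix the nilpotency class.

The classical method does in fact produce exponentially long numbers. Translation of the parameters $a\in\CC^k$ defines a unipotent linear action with orbit
\begin{equation}\label{eq:example}
\{(1,\ a_1-2,\ a_2-a_1^2,\ a_2,\ a_3-a_2^2,\ a_3,\ \dots,\ a_k-a_{k-1}^2,\ a_k)\}\subseteq\CC^{2k}.
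\end{equation}
Start at $(1,-2,0,\dots,0)$ and, from left to right, set each coordinate to zero when this is possible. The last coordinate ends up as $2^{2^{k-1}}$.

\subsection{Main results}\label{subsec:results}
We first say how a connected group $G\subseteq\GL_n(\CC)$ is given. Fix a Borel subgroup $B=T\ltimes U$, with $T$ a maximal torus and $U$ unipotent, and a Levi subgroup $L\supseteq T$ of $G$. By the Lie--Kolchin theorem there is a basis in which $T$ is diagonal and $U$ is lower unitriangular. The input describes $G$ in such a basis by:
\begin{itemize}
\item a weight matrix $M\in\Mat_{d,n}(\ZZ)$ for $T$, in binary, with columns $m^{(1)},\dots,m^{(n)}$, so that $T$ consists of the diagonal matrices with entries $\prod_i t_i^{m_{ij}}$, $j\in[n]$, for $t\in(\CC^\times)^d$;
\item a basis of $\uu=\Lie U$;
\item root vectors $F_1,\dots,F_c$, one for each root of $L$, with the negative roots listed first.
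\end{itemize}
Thus $c=2\dim G/B$. The group is solvable exactly when $c=0$, and bounding $c$ is the same as bounding the semisimple rank. If $\uu=0$, this is the input model of \cite{BDMWW}. The entries of the matrices and of $v,w$ lie in a number field $K$, which is also part of the input. We write $N$ for the total bit-length. All algorithms are deterministic.

\begin{theorem}\label{thm:main}
Let a connected group $G$ and vectors $v,w\in K^n$ be given as above.
\begin{enumerate}
\item We can decide whether $O_v=O_w$ in time $N^{O(c+1)}$.
\item If the unipotent radical of $G$ is a direct factor, we can decide whether $\overline{O_v}\cap\overline{O_w}\neq\emptyset$ in time polynomial in $N$, for each fixed $c$.
\end{enumerate}
In particular, there are polynomial time algorithms for orbit equality for all connected solvable groups, and for orbit closure intersection for all connected nilpotent groups.
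\end{theorem}

Part (2) also covers all connected reductive groups of bounded semisimple rank, with a central torus of any dimension. The two opening questions have $c=0$ and $c=2$. Unless $\mathrm P=\mathrm{NP}$, the hypothesis in part (2) cannot be dropped, and there is no corresponding statement for containment.

\begin{theorem}\label{thm:hard}
The following problems are NP-hard, even if $T$ is one-dimensional, $U$ is commutative, and all input numbers are bounded integers:
\begin{enumerate}
\item orbit closure containment for the commutative groups $T\times U$;
\item orbit closure intersection, with $w=0$, for the metabelian groups $T\ltimes U$.
\end{enumerate}
\end{theorem}

Since orbits of unipotent groups are closed, we arrive at the following classification.
\begin{center}
\begin{tabular}{l|ccc}
connected groups & equality & intersection & containment\\ \hline
tori \cite{BDMWW} & P & P & P\\
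unipotent & P & P & P\\
commutative, or nilpotent & P & P & NP-hard\\
solvable & P & NP-hard & NP-hard
\end{tabular}
\end{center}

The algorithms rest on two structural results. The first has no analogue for tori, whose orbit closures can require equations of exponential degree even when the weights are bounded.

\begin{theorem}\label{thm:degree}
The ideal of any orbit of a unipotent subgroup of $\GL_n(\CC)$ is generated by polynomials of degree at most $2n^3$.
\end{theorem}

The second says that all the exponential growth can be confined to the torus.

\begin{theorem}\label{thm:short}
If $w\in Bv$, then $w=u_1tu_2v$ for some $t\in T$ and some $u_1,u_2\in U$ with entries in $K$ of bit-length $\poly(N)$.
\end{theorem}

\subsection{Ideas of the proofs}\label{subsec:ideas}
Our algorithm for solvable groups also follows the flag. It maintains points $p\in Uv$ and $q\in Uw$ whose first $j$ coordinates agree up to the action of $T$. Passing from $j-1$ to $j$ takes linear algebra and one call to the torus algorithm, but it can multiply the bit-length by a polynomial factor. After each step we therefore replace $(p,q)$ by a short pair, which we find by lattice reduction.

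Most of the work goes into showing that a short pair exists. The degree bound shows that certain natural coordinates on $Uv$ are polynomials of low degree. It comes from Skoda's division theorem, a tool that Brownawell \cite{Brownawell} used for the effective Nullstellensatz. Siegel's lemma then gives polynomials whose coefficients are small both before and after applying the possibly huge element $t$. Their common zero is the point $p$.

For a general group we use that $G/B$ is projective, much as in Borel's fixed point theorem. This shows that each $G$-orbit contains only a few ``most degenerate'' $B$-orbits, and we compare these.

\subsection{Organization of the paper}\label{subsec:org}
Section~\ref{sec:prelim} collects the results we cite, and Section~\ref{sec:unip} sets up coordinates on unipotent orbits. Theorem~\ref{thm:degree} is proved in Section~\ref{sec:degree}, and Theorem~\ref{thm:short} in Section~\ref{sec:small}. Section~\ref{sec:solvable} proves Theorem~\ref{thm:main}(1) for solvable groups, and Section~\ref{sec:general} deduces the general case. Section~\ref{sec:closure} treats orbit closures and proves Theorems~\ref{thm:main}(2) and~\ref{thm:hard}. Section~\ref{sec:future} lists open problems.

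\medskip\noindent\textbf{Conventions.}
Each $\poly(\cdot)$ is a polynomial with absolute constants, which we do not optimize. The coordinate functions on $\CC^n$ are $z_1,\dots,z_n$, and $v_{\le j}=(v_1,\dots,v_j)$. The group $B$ acts on these truncations. For $t\in T$ with diagonal entries $t_j$ and $\lambda\in\ZZ^n$, put $t^\lambda=\prod_j t_j^{\lambda_j}$. We write $\ker M$ for the integer kernel of $M$. Basic facts on algebraic groups are taken from \cite{Borel}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic numbers}
The field $K=\QQ(\theta)$, of degree $\delta$, is given by the minimal polynomial of an algebraic integer $\theta$. Its elements are given by their coefficients in the basis $1,\theta,\dots,\theta^{\delta-1}$. The answers to Problem~\ref{prob:main} do not depend on the embedding $K\subset\CC$, because automorphisms of $\CC$ preserve Zariski closures.

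Let $\|a\|$ be the largest modulus of a conjugate of $a\in K$. It agrees with the largest modulus of a coefficient of $a$ up to a factor $2^{\poly(N)}$. If $a$ is an algebraic integer, then $\disc(\theta)\,a\in\ZZ[\theta]$. The absolute values $|\cdot|_\nu$ at the places of $K$ are normalized so that $\prod_\nu|a|_\nu=1$ for $a\neq0$.

A family of elements of $K$, possibly of exponential cardinality, is \emph{small} if there is a positive integer $r\le2^{\poly(N)}$ such that, for every member $a$, the number $ra$ is an algebraic integer with $\|ra\|\le2^{\poly(N)}$. A single number is small if and only if it has bit-length $\poly(N)$. We use two standard facts.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $a\ne0$ is small, then so is $a^{-1}$. Moreover $\bigl|\log|a|_\nu\bigr|\le\poly(N)$ for all $\nu$, and $|a|_\nu\ne1$ for at most $\poly(N)$ places.
\item\label{H2} A finite family that contains $1$ and satisfies $\sum_\nu\log\max_a|a|_\nu\le\poly(N)$ is small. (Take for $r$ the norm of the denominator ideal.)
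\end{enumerate}
A polynomial in at most $n^2$ variables is \emph{small} if it has degree $\poly(N)$ and its coefficients form a small family. It has at most $2^{\poly(N)}$ monomials. Hence substituting small polynomials into a small polynomial gives a small polynomial.

\subsection{Tori}
Ge \cite{Ge} showed that one can test in polynomial time whether $\prod_i a_i^{\lambda_i}=1$, where the field $K$, the $a_i\in K^\times$ and the binary integers $\lambda_i$ are all part of the input. As observed in \cite[\S5.1]{BDMWW}, the orbit equality algorithm for tori therefore runs in polynomial time over $K$.

\begin{lemma}\label{lem:power}
Given $a_i\in K^\times$, integers $\lambda_i$ in binary, and $b$ in unary, we can decide in polynomial time whether all numerators and denominators of the coefficients of $\chi=\prod_i a_i^{\lambda_i}$ are less than $2^b$ in absolute value. If so, we can compute $\chi$.
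\end{lemma}
\begin{proof}
Take the least prime $P$ that divides no denominator of a coefficient of any $a_i^{\pm1}$. Compute the image of $\chi$ in $\ZZ[\theta]/(P^{2b+2})$ by repeated squaring. Rational reconstruction gives at most one candidate of the required size, and Ge's test tells whether it equals $\chi$.
\end{proof}

\subsection{Four further tools}
\begin{lemma}[Siegel; see {\cite[\S2.9]{BG}}]\label{lem:siegel}
A system of $r$ homogeneous linear equations in $s>2r$ unknowns, with integer coefficients bounded by $Z\ge1$, has a nonzero integer solution bounded by $sZ$.
\end{lemma}

\begin{lemma}[\cite{LLL}]\label{lem:lll}
Given a lattice of rank $r$ in $\QQ^k$ and a linear form that does not vanish on it, we can find in polynomial time a lattice vector outside the kernel of the form whose length is at most $2^r$ times the least possible.
\end{lemma}
\begin{proof}
Let $b_1,\dots,b_r$ be an LLL-reduced basis. If $b_j$ is the last basis vector occurring in a lattice vector $a$, then $|a|\ge|b_j^*|\ge2^{-r}|b_i|$ for all $i\le j$. If $a$ is outside the kernel, so is one of these $b_i$.
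\end{proof}

\begin{theorem}[Skoda {\cite[Th\'eor\`eme~1]{Skoda}}]\label{thm:skoda}
Let $g_0,\dots,g_j$ and $f$ be entire functions on $\CC^r$, where $1\le r\le j$. Put $|g|^2=\sum_i|g_i|^2$, and let $k>r+1$. If $\int|f|^2|g|^{-2k}<\infty$, then $f=\sum_i g_if_i$ for entire functions $f_i$ with $\int|f_i|^2|g|^{-2(k-1)}<\infty$.
\end{theorem}

\begin{theorem}[Sampling; see {\cite[Chapter~13]{BPR}}]\label{thm:sample}
Given $s$ integer polynomials of degree at most $D$ in $k$ real variables, with coefficients of bit-length $b$, we can compute in time $(sD)^{O(k)}\poly(b)$ a finite set that meets every connected component of every set on which the polynomials have prescribed signs. The coordinates of each point are given as rational functions of one real algebraic number.
\end{theorem}

By factoring polynomials \cite{LLL} and adjoining $\sqrt{-1}$, we can convert each sample point in polynomial time to the number field format above.

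\section{Orbits of unipotent groups}\label{sec:unip}
This section recalls the classical normal form. It then introduces a second system of coordinates on a $U$-orbit, in which degrees and bit-lengths are easier to follow.

\subsection{The normal form}\label{subsec:normal}
Call $j\in[n]$ a \emph{jump} of $v$ if $(Xv)_{\le j}=e_j$ for some $X\in\uu$, and let $J$ be the set of jumps. The vector $(Xv)_{\le j}$ depends only on $v_{<j}$, and $\uu bv=b\uu v$ for $b\in B$. So whether $j$ is a jump depends only on the $B$-orbit of $v_{<j}$. Note that $1\notin J$.

Put $O_j=Uv_{\le j}\subseteq\CC^j$. The stabilizer of $v_{<j}$ in $U$ is connected. It acts by translations on the line above $v_{<j}$, and it does so nontrivially exactly when $j\in J$. Hence $O_j=O_{j-1}\times\CC$ if $j\in J$. Otherwise $O_j\to O_{j-1}$ is a bijective map of homogeneous spaces, and thus an isomorphism. By induction, $O_j$ is closed, and the functions $z_i$ with $i\in J\cap[j]$ identify it with an affine space.

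The \emph{normal form} $v^*$ is the unique point of $Uv$ that vanishes on $J$. To reach it, run through $j\in J$ in increasing order and replace the current point $p$ by $\exp(-p_jX)p$, where $(Xp)_{\le j}=e_j$. Thus $v^*\in K^n$. By uniqueness, $(tuv)^*=tv^*$ for $t\in T$ and $u\in U$. Let
\begin{equation}\label{eq:E}
E(v)=\bigl\{j\in\supp v^* \bigm| m^{(j)}\text{ is not in the $\QQ$-span of the }m^{(i)}\text{ with }i\in\supp v^*,\ i<j\bigr\}.
\end{equation}
Although $v^*$ can be exponentially long, as in \eqref{eq:example}, some of its coordinates are short.

\begin{lemma}\label{lem:pivots}
For $j\in E(v)$, the number $v_j^*$ is small.
\end{lemma}
\begin{proof}
There is a rational $A\in\Lie T$ of bit-length $\poly(N)$ with $A_{jj}=1$ and with $A_{ii}=0$ for all $i<j$ in $\supp v^*$. Then $(Av^*)_{\le j}=v_j^*e_j$. Write $v=uv^*$ with $u\in U$. We have $uAu^{-1}=A+Y$ with $Y\in\uu$, so $((A+Y)v)_{\le j}=v_j^*e_j$. As $j\notin J$, the number $v_j^*$ is the only $a$ for which $(Av)_{\le j}-ae_j\in(\uu v)_{\le j}$. Now apply Cramer's rule.
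\end{proof}

\subsection{Filtered coordinates}\label{subsec:coords}
A \emph{position} is a pair $\pi=(a,b)$ with $n\ge a>b\ge1$. Its \emph{level} is $\ell(\pi)=a-b$, and we put $\alpha_\pi=e_a-e_b\in\ZZ^n$. We order the positions by level, breaking ties by $b$. The \emph{leading position} of a nonzero strictly lower triangular matrix is the first position where it has a nonzero entry. It does not change under conjugation by $B$. For a space $\mathfrak a$ of such matrices, let $\Pi(\mathfrak a)$ be the set of leading positions that occur.

Let $g$ be lower unitriangular, and let $Z$ have leading position $\pi$ with $Z_\pi=1$. Then
\begin{equation}\label{eq:shift}
g\exp(aZ)\text{ and }\exp(aZ)g\text{ agree with $g$ before $\pi$, and have the entry $g_\pi+a$ at $\pi$.}
\end{equation}

Let $X_\pi$, for $\pi\in\Pi(\uu)$, be the reduced echelon basis of $\uu$. Since this basis is unique and $T$ normalizes $\uu$,
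\begin{equation}\label{eq:homog}
tX_\pi t^{-1}=t^{\alpha_\pi}X_\pi\qquad(t\in T).
\end{equation}
Let $H=\exp\hh$ be the stabilizer of $v$ in $U$, and let $Y_\pi$, for $\pi\in\Pi(\hh)$, be the reduced echelon basis of $\hh$. The set $I=\Pi(\uu)\setminus\Pi(\hh)$ depends only on $Bv$.

By \eqref{eq:shift}, each coset $gH\subseteq U$ contains exactly one matrix that vanishes on $\Pi(\hh)$. It is found by multiplying on the right by suitable matrices $\exp(aY_\pi)$, in increasing order of $\pi$. Define $x_\pi(gv)$, for $\pi\in I$, to be its entry at $\pi$. Conversely, for $x\in\CC^I$ there is exactly one $s(x)\in U$ that has the entries $x_\pi$ on $I$ and vanishes on $\Pi(\hh)$. It is found in the same way, using the $X_\pi$. Thus the $x_\pi$ are coordinates on $Uv$, with inverse map $x\mapsto s(x)v$.

We give a variable attached to a position $\pi$ the weight $\ell(\pi)$.

\begin{definition}
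Let $Q$ be a positive integer. Consider a family of polynomials over $K$, possibly constant, each attached to a position. It is \emph{$Q$-bounded} if each member $f$, attached to a position of level $\ell$, satisfies the following:
\begin{enumerate}
\item $f$ has weighted degree at most $\ell$;
\item the coefficients of $Q^\ell f$ are algebraic integers;
\item the sum of $\|a\|$ over the coefficients $a$ of $f$ is at most $Q^\ell$.
\end{enumerate}
\end{definition}

A $Q$-bounded family is also $QQ'$-bounded. More importantly, \emph{substituting a $Q$-bounded family into a $Q'$-bounded family gives a $QQ'$-bounded family}, as one sees monomial by monomial. So under composition the logarithms of the bounds add, whereas bit-lengths might have multiplied.

\begin{lemma}\label{lem:kappa}
There is $\kappa\le2^{\poly(N)}$ such that the maps
\[
x\mapsto s(x),\qquad g\mapsto x(gv),\qquad (a,x)\mapsto x\bigl(\exp(aX_\sigma)s(x)v\bigr)\quad(\sigma\in\Pi(\uu))
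\]
are given by $\kappa$-bounded polynomials, where $a$ is attached to $\sigma$. They can be evaluated at points over $K$ in polynomial time. For $\sigma\in I$, the third map adds $a$ to $x_\sigma$ and fixes the $x_\pi$ with $\pi<\sigma$.
\end{lemma}
\begin{proof}
Subtraction is $2$-bounded. So is multiplication of unitriangular matrices, since an entry of level $\ell$ of a product is a sum of $\ell+1\le2^\ell$ monomials of weighted degree $\ell$. The maps $a\mapsto\exp(aX_\pi)$ and $a\mapsto\exp(aY_\pi)$ are $2^{\poly(N)}$-bounded. Each map in the lemma is a composition of $O(n^2)$ such operations. This gives $\kappa$, and it also bounds the intermediate results of an evaluation. The last claim follows from \eqref{eq:shift}.
\end{proof}

\subsection{Leading monomials}
An element $X\in\uu$ acts on functions, on $\CC^n$ or on an orbit, by the derivation $(Xf)(z)=\frac d{da}f(\exp(aX)z)|_{a=0}$. By Lemma~\ref{lem:kappa}, each $X_\sigma$ lowers the weighted degree in the $x_\pi$ by at least $\ell(\sigma)$. For $\sigma\in I$ it has the form
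\begin{equation}\label{eq:field}
X_\sigma=\frac{\partial}{\partial x_\sigma}+\sum_{\pi>\sigma}f_{\sigma\pi}\frac{\partial}{\partial x_\pi},
\end{equation}
where $f_{\sigma\pi}$ has weighted degree at most $\ell(\pi)-\ell(\sigma)$.

Order the monomials $x^\gamma$, $\gamma\in\ZZ_{\ge0}^I$, by weighted degree, and then lexicographically with later positions more significant. This is a monomial order $\prec$. Write $X^\eta=\prod_{\pi\in I}X_\pi^{\eta_\pi}$ for the composition of derivations in a fixed order, and put $\alpha(\eta)=\sum_\pi\eta_\pi\alpha_\pi$.

\begin{lemma}\label{lem:leading}
Let $f\in\CC[Uv]$ have leading monomial $x^\gamma$. If $\eta\le\gamma$ entrywise, then $X^\eta f$ has leading monomial $x^{\gamma-\eta}$. If $\eta\succ\gamma$, then $X^\eta f=0$. In particular, $X^\gamma f$ is a nonzero constant, and $\gamma$ is the largest $\eta$ with $X^\eta f\neq0$.
\end{lemma}
\begin{proof}
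For $\pi>\sigma$, a monomial of $x_\sigma f_{\sigma\pi}$ has weighted degree at most $\ell(\pi)$ and involves only variables before $\pi$. So it is smaller than $x_\pi$. By \eqref{eq:field}, $x_\sigma X_\sigma x^\beta$ equals $\beta_\sigma x^\beta$ plus smaller monomials. The first claim follows by induction. Induction also shows that all monomials of $x^\eta X^\eta f$ are at most $x^\gamma$, which gives the second claim.
\end{proof}

\section{Degree bounds for unipotent orbits}\label{sec:degree}
In this section $U$ and $v$ may have arbitrary complex entries. We keep the notation $O_j$ and $J$ of \S\ref{subsec:normal}. Let $P^j_k$ be the space of restrictions to $O_j$ of polynomials in $z_1,\dots,z_j$ of degree at most $k$.

\begin{theorem}\label{thm:deg2}
If $f\in\CC[O_j]$ is annihilated by every product of $n$ elements of $\uu$, then $f\in P^j_{2n^3}$.
\end{theorem}

We first bound the growth of $f$ and then convert growth into degree. Put $\rho_j=(1+\sum_{i\le j}|z_i|^2)^{1/2}$ and $r=\dim O_j\le n-1$. Implied constants in this section may depend on all the data.

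\begin{lemma}\label{lem:growth}
Let $f\in\CC[O_j]$ and $k\ge0$. If $Xf=O(\rho_j^k)$ on $O_j$ for every $X\in\uu$, then $f=O(\rho_j^{k+r})$.
\end{lemma}
\begin{proof}
We may assume $r\ge1$. The stabilizers of the points of $O_j$ are conjugate under $U$, so their Lie algebras have the same leading positions. The $r$ vector fields $X_\pi$ belonging to the remaining positions are therefore independent at every point of $O_j$. Their matrix $((X_\pi z)_i)$, with $i\in J\cap[j]$, has entries linear in $z$. Its determinant has no zero on $O_j\cong\CC^r$, so it is constant. By Cramer's rule, each $\partial/\partial z_i$ with $i\in J\cap[j]$ is a combination of the $X_\pi$ with coefficients that are $O(\rho_j^{r-1})$. Hence $\partial f/\partial z_i=O(\rho_j^{k+r-1})$.

Suppose that $|f|/\rho_j^{k+r}$ is unbounded. By curve selection, it tends to infinity along a semialgebraic curve $z(s)$ in $O_j$, given by convergent Puiseux series as $s\to\infty$. The curve is unbounded, so $\rho_j(z(s))$ has order $s^a$ for some $a>0$, and $z'(s)=O(s^{a-1})$. Then $\frac d{ds}f(z(s))=O(s^{a(k+r)-1})$. Integrating gives $f(z(s))=O(s^{a(k+r)})$, a contradiction.
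\end{proof}

Let $A_k^j$ be the space of holomorphic functions $f$ on $O_j\cong\CC^r$ with $\int|f|^2\rho_j^{-2k}<\infty$. The integral is taken with respect to Lebesgue measure in the jump coordinates.

\begin{lemma}\label{lem:L2}
For all integers $k\ge0$ we have $A^j_k\subseteq P^j_{k+jn^2}$.
\end{lemma}
\begin{proof}
We use induction on $j$. The claim is trivial when $O_j$ is a point, which includes the case $j=0$.

Suppose $j\in J$, so that $O_j=O_{j-1}\times\CC$. Expand $f\in A^j_k$ as $\sum_if_iz_j^i$. The powers of $z_j$ are orthogonal on circles. The integral $\int_\CC|z|^{2i}(\rho^2+|z|^2)^{-k}$ is infinite for $i\ge k-1$, and otherwise it is a positive constant times $\rho^{-2(k-i-1)}$. Hence $f_i=0$ for $i\ge k-1$, and $f_i\in A^{j-1}_{k-i-1}$ for the other $i$. The claim follows by induction.

Suppose $j\notin J$, and identify $O_j$ with $O_{j-1}$. For $X\in\uu$, the function $Xz_j$ is linear in $z_{<j}$. So Lemma~\ref{lem:growth} on $O_{j-1}$ gives $z_j=O(\rho_{j-1}^n)$, and thus $\rho_j=O(\rho_{j-1}^n)$. It follows that
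\[
A^j_n\subseteq A^{j-1}_{n^2}\subseteq P^{j-1}_{jn^2}.
\]
This settles $k\le n$. For $k>n$, Theorem~\ref{thm:skoda} with $g=(1,z_1,\dots,z_j)$ gives $A^j_k\subseteq P^j_1A^j_{k-1}$. Iterating, $A^j_k\subseteq P^j_{k-n}A^j_n\subseteq P^j_{k+jn^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deg2}]
All derivatives of $f$ of order $n-1$ along $\uu$ are constant. Applying Lemma~\ref{lem:growth} $n-1$ times gives $f=O(\rho_j^{r(n-1)})$. Since $\rho_j^{-2(r+1)}$ is integrable, $f\in A^j_{rn+1}\subseteq A^j_{n^2}$. Now apply Lemma~\ref{lem:L2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
After a change of basis, the group is lower unitriangular. For $j\notin J$, the function $z_j$ on $O_j\cong O_{j-1}$ is annihilated by all products of $n$ elements of $\uu$. So it agrees with a polynomial $f_j(z_{<j})$ of degree at most $2n^3$. The polynomials $z_j-f_j(z_{<j})$ generate a prime ideal whose zero set is the orbit.
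\end{proof}

Each element of $\uu$ lowers weighted degrees, and $\ell(\pi)\le n-1$. So Theorem~\ref{thm:deg2} also applies to the filtered coordinates.

\begin{corollary}\label{cor:coords}
Each $x_\pi$ is the restriction to $Uv$ of a polynomial of degree at most $2n^3$.
\end{corollary}

\section{Small matched pairs}\label{sec:small}
Throughout this section we assume $w\in Bv$, and we put $O=Uv$ and $O'=Uw$. Let $x_\pi$ and $y_\pi$, for $\pi\in I$, be the filtered coordinates on $O$ and $O'$, based at $v$ and $w$ respectively. We take $\kappa$ as in Lemma~\ref{lem:kappa} for both orbits.

Call $t\in T$ \emph{admissible} if $tO=O'$. The admissible elements form a coset of $D=\{t\in T\mid tO=O\}$. Let $\Lambda$ be the lattice of all $\lambda\in\ZZ^n$ whose character is trivial on $D$. Thus $\lambda\in\Lambda$ if and only if $t^\lambda$ has the same value for all admissible $t$. For $\lambda\in\Lambda$, the symbol $t^\lambda$ will denote this value.

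\begin{definition}
A pair $(p,q)\in O\times O'$ is \emph{matched} if $tp=q$ for every admissible $t$. It is \emph{$Q$-bounded} if $p,q\in K^n$ and the coordinates $x(p)$, $y(q)$ are $Q$-bounded.
\end{definition}

If $(p,q)$ is matched, then $D$ is the stabilizer of $p$ in $T$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda=\ker M+\sum_{j\in\supp p}\ZZ e_j,\qquad t^\lambda=1\ \ (\lambda\in\ker M),\qquad t^{e_j}=q_j/p_j\ \ (j\in\supp p).
\end{equation}
The pair $(v^*,w^*)$ is matched. In particular, $t^\lambda\in K^\times$ for all $\lambda\in\Lambda$. The goal of this section is to find a much shorter matched pair.

\begin{theorem}\label{thm:pair}
There is a $Q_0$-bounded matched pair for some $Q_0\le2^{\poly(N)}$.
\end{theorem}

\begin{lemma}\label{lem:places}
There is a nonempty set $\mathcal S$ of at most $\poly(N)$ places of $K$ such that $|t^\lambda|_\nu=1$ for all $\lambda\in\Lambda$ and all $\nu\notin\mathcal S$.
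\end{lemma}
\begin{proof}
We have $E(v)=E(w)$. By \eqref{eq:Lambda} for the pair $(v^*,w^*)$, the lattice spanned by $\ker M$ and the $e_j$ with $j\in E(v)$ has finite index in $\Lambda$. For these $j$, the number $t^{e_j}=w_j^*/v_j^*$ is small by Lemma~\ref{lem:pivots}. Now use \ref{H1}.
\end{proof}

The next proposition is the heart of the argument.

\begin{proposition}\label{prop:psi}
For each $\sigma\in I$ there are small polynomials $\Psi_\sigma,\Psi'_\sigma\in K[z_1,\dots,z_n]$ such that:
\begin{enumerate}
\item $\Psi_\sigma|_O$ has leading monomial $x_\sigma$, and $\Psi'_\sigma|_{O'}$ has leading monomial $y_\sigma$;
\item for every admissible $t$, the polynomial $\Psi'_\sigma(tz)$ is a nonzero multiple of $\Psi_\sigma(z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We look for a polynomial $\Phi$ with small integer coefficients whose leading monomial on $O$ involves $x_\sigma$, and whose monomials are all rescaled by $t$ in roughly the same way.

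\medskip\noindent\textbf{Step 1: few leading monomials avoid $x_\sigma$.}
Let $P_k=P^n_k$ and $h_k=\dim P_k$, and put $\Delta=26\delta n^3$. Since $1\le h_k\le(k+1)^n$, the sequence $h_0,h_\Delta,h_{2\Delta},\dots$ cannot double more than $\poly(N)$ times in a row. Fix $k\le\poly(N)$ with $h_{k+\Delta}\le2h_k$.

Let $\Gamma$ be the set of leading exponents $\gamma$ of nonzero elements of $P_k$ for which $\gamma_\sigma=0$. By Corollary~\ref{cor:coords}, $x_\sigma^iP_k\subseteq P_{k+\Delta}$ for $0\le i<13\delta$. The vectors $\gamma+ie_\sigma$ are thus distinct leading exponents of elements of $P_{k+\Delta}$. So $13\delta|\Gamma|\le2h_k$, and hence
\begin{equation}\label{eq:count}
h_k>6\delta|\Gamma|.
\end{equation}
Choose a set $\mathcal B\subset\ZZ_{\ge0}^n$ such that the monomials $z^\beta$, $\beta\in\mathcal B$, have degree at most $k$ and restrict to a basis of $P_k$.

\medskip\noindent\textbf{Step 2: two constants.}
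The polynomial $X^\gamma z^\beta$ vanishes if $\sum_\pi\gamma_\pi>nk$. So the numbers $(X^\gamma z^\beta)(v)$ and $(X^\gamma z^\beta)(w)$, for all $\gamma$ and all $\beta\in\mathcal B$, form a small family. For $\Phi=\sum_\beta a_\beta z^\beta$ with $a_\beta\in\ZZ$, a condition $(X^\gamma\Phi)(v)=0$ therefore amounts to $\delta$ linear equations with integer coefficients bounded by $2^{\poly(N)}$. By Lemma~\ref{lem:siegel}, there is $C\le2^{\poly(N)}$ with the following property.
\begin{itemize}
\item[$(*)$] If $\mathcal B'\subseteq\mathcal B$ and $\Gamma'\subseteq\Gamma$ satisfy $|\mathcal B'|>2\delta|\Gamma'|$, then there is a nonzero $\Phi=\sum_{\beta\in\mathcal B'}a_\beta z^\beta$, with integers $|a_\beta|\le C$, such that $(X^\gamma\Phi)(v)=0$ for all $\gamma\in\Gamma'$.
\end{itemize}
By \ref{H1} and the triangle inequality, there is also $1\le\tau\le\poly(N)$ with the following property. For every $\Phi=\sum_{\beta\in\mathcal B}a_\beta z^\beta$ with integers $|a_\beta|\le C$, every $\gamma$ with $(X^\gamma\Phi)(v)\ne0$, every place $\nu$, and all $\xi_\beta\in K$,
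\begin{equation}\label{eq:tau}
\Bigl|\sum_\beta a_\beta\xi_\beta\,(X^\gamma z^\beta)(w)\Bigr|_\nu\le e^{\tau}\,\bigl|(X^\gamma\Phi)(v)\bigr|_\nu\,\max_\beta|\xi_\beta|_\nu.
\end{equation}
Both $C$ and $\tau$ are fixed before we choose $\mathcal B'$.

\medskip\noindent\textbf{Step 3: a cluster of monomials.}
Let $\mathcal S$ be as in Lemma~\ref{lem:places}, and let $s=|\mathcal S|$. For $\lambda\in\Lambda$ and $\nu\in\mathcal S$, put $\phi_\nu(\lambda)=-\log|t^\lambda|_\nu$. By the product formula, $\phi=(\phi_\nu)$ maps $\Lambda$ to the hyperplane of $\RR^{\mathcal S}$ where the coordinates sum to zero. Extend $\phi$ to a homomorphism from $\ZZ^n$ to this hyperplane.

Put $R=s^2\tau$. For a coset $\Omega$ of $\Lambda$ in $\ZZ^n$, and $\mu\in\RR^{\mathcal S}$ with $\sum_\nu\mu_\nu=R$, define
\begin{align*}
\mathcal B'&=\{\beta\in\mathcal B\mid\beta\in\Omega,\ \phi_\nu(\beta)\le\mu_\nu\text{ for all }\nu\in\mathcal S\},\\
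\Gamma'&=\{\gamma\in\Gamma\mid\alpha(\gamma)\in\Omega,\ \phi_\nu(\alpha(\gamma))\le\mu_\nu+\tau\text{ for all }\nu\in\mathcal S\}.
\end{align*}
A given $\beta\in\mathcal B$ lies in $\mathcal B'$ for one coset $\Omega$ and for all $\mu$ in a translate of the simplex $\{\mu\ge0,\ \sum_\nu\mu_\nu=R\}$. The same holds for a given $\gamma\in\Gamma$ and $\Gamma'$, with $R+s\tau$ in place of $R$. The volumes of these two simplices have ratio $(1+1/s)^{s-1}<3$. Summing over $\Omega$, integrating over $\mu$, and using \eqref{eq:count}, we find $\Omega$ and $\mu$ with $|\mathcal B'|>2\delta|\Gamma'|$. Let $\Phi$ be given by $(*)$ for this choice.

\medskip\noindent\textbf{Step 4: the leading monomial of $\Phi$.}
Fix $\beta_0\in\mathcal B'$, and put $\Phi'=\sum_{\beta\in\mathcal B'}a_\beta t^{\beta_0-\beta}z^\beta$. This is well defined because $\beta_0-\beta\in\Lambda$. It is small by \ref{H2}, since
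\[
\sum_\nu\log\max_{\beta\in\mathcal B'}|t^{\beta_0-\beta}|_\nu\le\sum_{\nu\in\mathcal S}\bigl(\mu_\nu-\phi_\nu(\beta_0)\bigr)=R.
\]
For every admissible $t$ we have $\Phi'(tz)=t^{\beta_0}\Phi(z)$. By \eqref{eq:homog}, for every $\eta$,
\begin{equation}\label{eq:twist}
(X^\eta\Phi')(tz)=t^{\beta_0-\alpha(\eta)}(X^\eta\Phi)(z).
\end{equation}

The restriction $\Phi|_O$ is nonzero by the choice of $\mathcal B$. Let $\gamma$ be its leading exponent. By Lemma~\ref{lem:leading} and \eqref{eq:twist}, $\gamma$ is also the leading exponent of $\Phi'|_{O'}$. Both $X^\gamma\Phi|_O$ and $X^\gamma\Phi'|_{O'}$ are nonzero constants, so
\[
(X^\gamma\Phi')(w)=t^{\beta_0-\alpha(\gamma)}(X^\gamma\Phi)(v)\neq0
\]
for every admissible $t$. The left side does not depend on $t$, so $\alpha(\gamma)\in\Omega$. Now apply \eqref{eq:tau} with $\xi_\beta=t^{\beta_0-\beta}$ for $\beta\in\mathcal B'$, and $\xi_\beta=0$ otherwise. This gives
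\[
\phi_\nu(\alpha(\gamma))\le\max_{\beta\in\mathcal B'}\phi_\nu(\beta)+\tau\le\mu_\nu+\tau\qquad(\nu\in\mathcal S).
\]
If $\gamma_\sigma=0$, then $\gamma\in\Gamma'$, and so $(X^\gamma\Phi)(v)=0$. This is a contradiction. Hence $\gamma_\sigma>0$.

Set $\Psi_\sigma=X^{\gamma-e_\sigma}\Phi$ and $\Psi'_\sigma=X^{\gamma-e_\sigma}\Phi'$. These are small, as we differentiate at most $nk$ times. Property (1) follows from Lemma~\ref{lem:leading}, and (2) from \eqref{eq:twist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
A monomial smaller than $x_\sigma$ has weighted degree at most $\ell(\sigma)$ and involves only variables before $\sigma$. The polynomial $\Psi_\sigma(s(x)v)$ is small by Lemma~\ref{lem:kappa}, and we may divide by its leading coefficient by \ref{H1}. So on $O$ the equation $\Psi_\sigma=0$ takes the form
\[
x_\sigma=f_\sigma(x_\pi:\pi<\sigma),
\]
where $f_\sigma$ is $2^{\poly(N)}$-bounded. These equations have a unique common solution $p$. It is obtained by at most $n^2$ substitutions, so $x(p)$ is $2^{\poly(N)}$-bounded. In the same way, the $\Psi'_\sigma$ have a unique common zero $q\in O'$, and $y(q)$ is $2^{\poly(N)}$-bounded. By Proposition~\ref{prop:psi}(2), $tp=q$ for every admissible $t$.
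\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $(p,q)$ be as in Theorem~\ref{thm:pair}. By Lemma~\ref{lem:kappa}, $p=u_2v$ and $q=u_1^{-1}w$ with $u_1,u_2\in U$ of bit-length $\poly(N)$. Take any admissible $t$.
\end{proof}

\section{Orbit equality for solvable groups}\label{sec:solvable}
We first show how to turn any matched pair into a short one. We then use this after every step along the flag.

\subsection{Shortening a matched pair}
We keep the notation of Section~\ref{sec:small}. Let $\sigma\in I$ with $\alpha_\sigma\in\Lambda$, and put $\chi_\sigma=t^{\alpha_\sigma}$. A \emph{$\sigma$-move} with parameter $a\in K$ is the map
\[
(p,q)\mapsto\bigl(\exp(aX_\sigma)p,\ \exp(\chi_\sigma aX_\sigma)q\bigr).
\]
By \eqref{eq:homog} it preserves matched pairs. It fixes the coordinates before $\sigma$ and adds $(a,\chi_\sigma a)$ to $(x_\sigma,y_\sigma)$. The parameters $a$ and $\chi_\sigma a$ are differences of new and old coordinates. So Lemma~\ref{lem:kappa} gives the following.
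\begin{itemize}
\item[$(**)$] If the old pair and the new values of $x_\sigma,y_\sigma$ are $Q$-bounded, then the new pair is $2\kappa Q$-bounded.
\end{itemize}

\begin{lemma}\label{lem:move}
Suppose that two matched pairs over $K$ have the same coordinates before $\sigma$. Then either they also agree at $\sigma$, or $\alpha_\sigma\in\Lambda$ and a $\sigma$-move makes them agree at $\sigma$.
\end{lemma}
\begin{proof}
Let the pairs be $(p,q)$ and $(p',q')$, and put $a=x_\sigma(p')-x_\sigma(p)$. By Lemma~\ref{lem:kappa}, $p'=u\exp(aX_\sigma)p$, where $u$ is a product of matrices $\exp(a_\pi X_\pi)$ with $\pi\in I$ and $\pi>\sigma$. Apply an admissible $t$ and use \eqref{eq:homog}. This gives $y_\sigma(q')-y_\sigma(q)=t^{\alpha_\sigma}a$. As this holds for every admissible $t$, either $a=0$ or $\alpha_\sigma\in\Lambda$.
\end{proof}

\begin{proposition}\label{prop:shorten}
Given the coordinates of a matched pair over $K$, of bit-length $b$, we can compute a $2^{\poly(N)}$-bounded matched pair in time $\poly(N,b)$. The bound on the output does not depend on $b$.
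\end{proposition}
\begin{proof}
We treat the positions of $I$ in increasing order. We maintain a matched pair and an integer $Q$, initially $1$, such that the coordinates already treated are $Q$-bounded. Let $\sigma$ be the next position, let $\ell=\ell(\sigma)$, and let $x_\sigma,y_\sigma$ be the current coordinates at $\sigma$.

\medskip\noindent\textbf{A short continuation exists.}
Put $Q_1=(2\kappa)^{n^2}Q_0$. Start from the pair of Theorem~\ref{thm:pair}, which is $Q_0Q$-bounded. By Lemma~\ref{lem:move}, at most $n^2$ moves make it agree with the current pair before $\sigma$. By $(**)$, the result is $Q_1Q$-bounded. Let $(\xi,\eta)$ be its coordinates at $\sigma$.

By Lemma~\ref{lem:move} again, either $(\xi,\eta)=(x_\sigma,y_\sigma)$, or $\alpha_\sigma\in\Lambda$ and $\chi_\sigma=(\eta-y_\sigma)/(\xi-x_\sigma)$. In the second case the bit-length of $\chi_\sigma$ is at most $b'$, where $b'$ is a fixed polynomial in $N$, $\log Q$ and the bit-length of the current pair.

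\medskip\noindent\textbf{Finding a short continuation.}
Using \eqref{eq:Lambda} for the current pair, we decide whether $\alpha_\sigma\in\Lambda$ by solving a linear system over $\ZZ$. If it is, we obtain $\chi_\sigma$ as a product of powers of the $q_j/p_j$, and we apply Lemma~\ref{lem:power} with the bound $b'$. If this returns $\chi_\sigma$, let
\[
\mathcal A=\{(x_\sigma+a,\ y_\sigma+\chi_\sigma a)\mid a\in K\}.
\]
In all other cases let $\mathcal A=\{(x_\sigma,y_\sigma)\}$. Either way, $(\xi,\eta)\in\mathcal A$.

Let $\mathcal L$ be the lattice of points of $\ZZ\times\ZZ[\theta]^2$ that lie in the $\QQ$-span of $\{1\}\times Q^\ell\mathcal A$. It has rank at most $\delta+1$, and a basis can be computed in polynomial time. Embed it in $\QQ^{1+2\delta}$ by keeping the first entry and dividing the coefficients of the other two entries by $Q^{2\ell}$. Since $(\xi,\eta)$ is $Q_1Q$-bounded, $\mathcal L$ contains
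\[
\disc(\theta)\,Q_1^\ell\cdot(1,\ Q^\ell\xi,\ Q^\ell\eta).
\]
The length of this vector is at most $2^{\poly(N)}$, \emph{independently of $Q$ and $b$}. By Lemma~\ref{lem:lll} we find $(r,\xi',\eta')\in\mathcal L$ with $r>0$ and length at most $2^{\poly(N)}$. Compute an integer $1\le r'\le2^{\poly(N)}$ with $\|\xi'\|,\|\eta'\|\le r'Q^{2\ell}$.

The point $(\xi',\eta')/(rQ^\ell)$ lies in $\mathcal A$ and is $rr'Q$-bounded. We make it the new value of $(x_\sigma,y_\sigma)$, by a $\sigma$-move if necessary, and we replace $Q$ by $rr'Q$.

\medskip\noindent\textbf{Analysis.}
Each of the at most $n^2$ rounds multiplies $Q$ by at most $2^{\poly(N)}$. So $Q\le2^{\poly(N)}$ throughout, and the final pair is $Q$-bounded. If the pair is $Q'$-bounded before a round, then by $(**)$ it is $2\kappa QQ'$-bounded afterwards, with the new $Q$. Hence all intermediate numbers have bit-length $\poly(N,b)$.
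\end{proof}

\subsection{The algorithm}
The \emph{$j$th truncated instance} consists of $v_{\le j}$, $w_{\le j}$ and the upper left $j\times j$ blocks of $T$ and $\uu$.

\begin{algorithm}\label{algo:solv}\emph{Orbit equality for $B=T\ltimes U$:}
\begin{description}
\item[Input] $M$, a basis of $\uu$, and $v,w\in K^n$.
\item[Step 0] Set $u=u'=1$. Throughout, write $p=uv$ and $q=u'w$. Perform Steps 1--3 for $j=1,\dots,n$.
\item[Step 1] If $j$ is a jump of $v$, find $X,X'\in\uu$ with $(Xp)_{\le j}=(X'q)_{\le j}=e_j$. Replace $u$ by $\exp(-p_jX)u$ and $u'$ by $\exp(-q_jX')u'$.
\item[Step 2] Test whether $q_{\le j}\in Tp_{\le j}$ with the torus algorithm. If not, answer $Bv\ne Bw$ and stop.
\item[Step 3] Apply Proposition~\ref{prop:shorten} to $(p_{\le j},q_{\le j})$ in the $j$th truncated instance. Replace $u,u'$ by elements of $U$ of bit-length $\poly(N)$ that send $v_{\le j},w_{\le j}$ to the resulting pair.
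\item[Output] If no test has failed, answer $Bv=Bw$.
\end{description}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (1), for $c=0$]
We show by induction that round $j$ is completed if and only if $w_{\le j}\in Bv_{\le j}$, and that in this case $(p_{\le j},q_{\le j})$ is a matched pair of the $j$th truncated instance.

Assume that round $j-1$ has been completed. Then $j$ is a jump of $v$ if and only if it is a jump of $w$. So Step 1 can be carried out, and it leaves $p_{<j}$ and $q_{<j}$ unchanged. Consider the situation after Step 1, and let $t\in T$ be any element with $tUv_{\le j}=Uw_{\le j}$. By induction, $tp_{<j}=q_{<j}$. If $j$ is a jump, then $p_j=q_j=0$. If not, then $tp_{\le j}$ and $q_{\le j}$ lie in the same $U$-orbit, on which the first $j-1$ coordinates determine the last. In both cases $tp_{\le j}=q_{\le j}$.

Thus, if $w_{\le j}\in Bv_{\le j}$, the test in Step 2 succeeds and the pair is matched. Conversely, if the test succeeds, then clearly $w_{\le j}\in Bv_{\le j}$. Step 3 keeps the pair matched. This proves correctness.

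For the running time, Step 1 is linear algebra over $K$. In Step 3, Lemma~\ref{lem:kappa} converts group elements of the truncated instance to coordinates and back. We lift such an element to $U$ by taking its logarithm, solving a linear system, and exponentiating. The new $u,u'$ have bit-length at most a fixed polynomial in $N$, whatever the old ones were. So each round takes time $\poly(N)$.
\end{proof}

\section{Orbit equality for connected groups}\label{sec:general}
We now reduce the general case to the solvable one. Let $\bb=\Lie B$, and define
\[
\varrho(p)=\sum_{j=1}^n\bigl(\dim(\uu p)_{\le j}+\dim(\bb p)_{\le j}\bigr).
\]
Each summand is $B$-invariant and lower semicontinuous.

\begin{proposition}\label{prop:minimal}
Let $Z\subseteq G$ be the set where $g\mapsto\varrho(gv)$ takes its minimum, and let $Z_0$ be a connected component of $Z$. Then $Z_0v$ is a single $B$-orbit.
\end{proposition}
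\begin{proof}
The set $Z_0$ is closed and stable under left multiplication by $B$. The quotient $B\backslash Z_0$ is connected and projective. So every $B$-invariant regular function on $Z_0$ is constant.

The $2n$ dimensions in $\varrho(gv)$ are lower semicontinuous and have a constant sum on $Z_0$. Hence each of them is constant there. In particular, the set of jumps is constant on $Z_0v$. The linear systems $(Xp)_{\le j}=e_j$ used to compute the normal form then have constant rank, so locally they have solutions that depend regularly on $p$. Thus $g\mapsto(gv)^*$ is regular on $Z_0$.

The normal form maps $Bp_{\le j}$ onto $Tp^*_{\le j}$, and its fibers are the $U$-orbits. Therefore $\dim(\bb p)_{\le j}-\dim(\uu p)_{\le j}$ is the rank of $\{m^{(i)}\mid i\in\supp p^*,\ i\le j\}$. It follows that the set $E=E(gv)$ of \eqref{eq:E} is constant on $Z_0$. The coordinates of $(gv)^*$ indexed by $E$ vanish nowhere on $Z_0$.

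Suppose that $j\notin E$ lies in the support of $(gv)^*$ for some $g\in Z_0$. Then there is $\lambda\in\ker M$ supported on $E\cup\{j\}$ with $\lambda_j>0$. The function $g\mapsto((gv)^*)^\lambda$ is regular and $B$-invariant, so it is a nonzero constant. Hence the support of $(gv)^*$ is constant on $Z_0$.

Now every $T$-invariant Laurent monomial on this support gives a $B$-invariant regular function on $Z_0$, which must be constant. Such monomials separate the $T$-orbits of vectors with a given support \cite[Corollary~5.2]{BDMWW}. So all the $(gv)^*$ lie in one $T$-orbit.
\end{proof}

Let $U^\pm\subseteq L$ be the subgroups generated by the positive and by the negative root groups. Each is the product of its root groups in any order. For $l\in L$, the dense open sets $lU^+TU^-$ and $TU^+U^-$ meet, so $lU^+$ meets $TU^+U^-$. Hence
\begin{equation}\label{eq:gauss}
L=TU^+U^-U^+,\qquad G=\bigcup_{\zeta\in\CC^c}B\,g(\zeta),\qquad g(\zeta):=\exp(\zeta_1F_1)\cdots\exp(\zeta_cF_c).
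\end{equation}

We will apply Theorem~\ref{thm:sample} to complex parameters by splitting them into real and imaginary parts. The rank of a complex matrix $A$ is determined by which coefficients of the characteristic polynomial of $AA^*$ vanish. We call these coefficients the \emph{rank polynomials} of $A$. To obtain rational coefficients, we replace $\theta$ by a complex variable $\vartheta$ and impose the minimal polynomial of $\theta$ as an equation. Each sample point then comes with an embedding of $K$, and the choice of embedding does not affect the answer.

\begin{algorithm}\label{algo:general}\emph{Orbit equality for a connected group:}
\begin{description}
\item[Input] $M$, a basis of $\uu$, the root vectors $F_1,\dots,F_c$, and $v,w\in K^n$.
\item[Step 1] Compute the rank polynomials of the $4n$ matrices whose ranks occur in $\varrho(g(\zeta)v)$ and $\varrho(g(\zeta')w)$.
\item[Step 2] Compute sample points $(\vartheta,\zeta,\zeta')\in\CC^{1+2c}$ for these polynomials together with the equation for $\vartheta$. Keep those at which the equation holds.
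\item[Step 3] For each of them, test whether $Bg(\zeta)v=Bg(\zeta')w$ by running Algorithm~\ref{algo:solv} over the number field of the sample point. Answer $O_v=O_w$ if and only if some test succeeds.
\end{description}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (1)]
If a test succeeds, then $O_v=O_w$. Conversely, suppose $O_v=O_w$, and choose a $B$-orbit in $O_v$ on which $\varrho$ is minimal. By \eqref{eq:gauss} it contains $g(\zeta)v$ and $g(\zeta')w$ for some $\zeta,\zeta'$. Consider the connected component of the sign condition that contains $(\theta,\zeta,\zeta')$. On it, $\vartheta$ and all the ranks are constant. By Proposition~\ref{prop:minimal}, the orbits $Bg(\zeta)v$ and $Bg(\zeta')w$ are constant on it as well. So the test succeeds at the sample point of this component.

There are $\poly(N)$ polynomials, of degree $\poly(N)$, in $O(c+1)$ real variables. They can be computed in time $N^{O(c+1)}$ by a division-free determinant algorithm. By Theorem~\ref{thm:sample}, Step 2 takes time $N^{O(c+1)}$. This also bounds the number and the bit-length of the instances in Step 3.
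\end{proof}

\section{Orbit closure intersection and containment}\label{sec:closure}

\subsection{Reduction to orbit equality}
Suppose that $G=L\times R$, where $R$ is the unipotent radical. The closure $\overline{Lv}$ contains a unique closed $L$-orbit, which is also its unique orbit of least dimension. Let $\tilde v$ be any point of this orbit. The following extends the reduction used for tori in \cite[\S6]{BDMWW}.

\begin{lemma}\label{lem:oci}
We have $\overline{Gv}\cap\overline{Gw}\neq\emptyset$ if and only if $G\tilde v=G\tilde w$.
\end{lemma}
\begin{proof}
The ``if'' direction is clear. For the converse, let $\varpi\colon\CC^n\to\CC^n/\!\!/L$ be the quotient map. The group $R$ acts on the affine variety $\CC^n/\!\!/L$, and $\varpi$ is equivariant. Orbits of unipotent groups on affine varieties are closed \cite[Theorem~2]{Ros}. So $\varpi(\overline{Gv})=R\varpi(v)$, and likewise for $w$. If the closures meet, then $\varpi(w)=\varpi(rv)$ for some $r\in R$. Each fiber of $\varpi$ contains exactly one closed $L$-orbit, so $L\tilde w=Lr\tilde v$.
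\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (2)]
By Lemma~\ref{lem:oci} and part (1), it suffices to compute $\tilde v$ and $\tilde w$. We use the following fact from \cite[\S\S3.2 and 6.1]{BDMWW}. For $p\in\CC^n$ with support $S$, the closed $T$-orbit in $\overline{Tp}$ contains the restriction $p|_{S'}$ of $p$ to a subset $S'\subseteq S$. The set $S'$ depends only on $S$ and $M$, and linear programming finds it in polynomial time. Write $\hat p=p|_{S'}$.

By the Hilbert--Mumford criterion \cite[Theorem~2.3]{BDMWW}, some one-parameter subgroup of $L$ sends $v$ to a point of $L\tilde v$ in the limit. Conjugating this subgroup into $T$, we find $l\in L$ such that $\overline{Tlv}$ meets $L\tilde v$. By \eqref{eq:gauss} we may take $l\in U^+U^-U^+$. Since $L\tilde v$ is closed and $T$-stable, it contains $\widehat{lv}$. On the other hand, $\widehat{lv}\in\overline{Lv}$ for every $l\in L$. So we may take for $\tilde v$ any point $\widehat{lv}$, with $l\in U^+U^-U^+$, whose $L$-orbit has the least possible dimension.

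Parametrize $l$ by $3c/2$ complex variables. Sampling the polynomials $|(lv)_j|^2$ lists all supports $S$ that occur. For each $S$, compute $S'$ and sample again, adding the rank polynomials of the map $\Lie L\to\CC^n$, $X\mapsto X\,(lv)|_{S'}$. Keep the sample points where the support is $S$. Among all the points kept, one of least rank gives $\tilde v$ over an extension of $K$.

This takes time $N^{O(c+1)}$. We compute $\tilde w$ over that extension in the same way, and then apply part (1). For fixed $c$, the total time is polynomial. Finally, every connected nilpotent group is of the form $T\times U$, which gives the last statement of the theorem.
\end{proof}

\subsection{Hardness}
As in \cite{BILPS}, the hardness comes from quadratic equations.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from monotone not-all-equal 3-SAT, which is NP-complete \cite{Schaefer}. Given triples of indices in $[k]$, it asks for $a\in\{\pm1\}^k$ that is nonconstant on each triple. Let $f\colon\CC^k\to\CC^r$ have the components $a_i^2$ for $i\in[k]$, and $(a_i+a_j+a_l)^2$ for each triple $(i,j,l)$. The instance is satisfiable if and only if the all-ones vector $\mathbf 1$ lies in $f(\CC^k)$. This image is closed, because $f$ is proper.

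Let $\beta$ be the symmetric bilinear map with $\beta(a,a)=f(a)$. On $\CC\oplus\CC^k\oplus\CC^r$ define
\[
X_a(s,z,y)=(0,\ sa,\ 2\beta(a,z))\qquad(a\in\CC^k).
\]
These matrices are strictly lower triangular and commute with each other. They form the Lie algebra of a commutative unipotent group $U$, and $\exp(X_a)(1,0,y)=(1,a,y+f(a))$.

For (1), let $T=\CC^\times$ act by scalars, and take $v=(1,0,0)$ and $w=(0,0,\mathbf 1)$. Then $O_v=\{t(1,a,f(a))\}$. The last block always lies in the closed set $f(\CC^k)$, so $w\in\overline{O_v}$ implies $\mathbf 1\in f(\CC^k)$. Conversely, if $f(a)=\mathbf 1$, then $(\epsilon^2,\epsilon a,\mathbf 1)\in O_v$ tends to $w$ as $\epsilon\to0$.

For (2), let $T=\CC^\times$ act on the three blocks with weights $2,1,0$. Conjugation by $t$ multiplies $X_a$ by $t^{-1}$, so $T$ normalizes $U$. For $v=(1,0,-\mathbf 1)$ we get $O_v=\{(t^2,ta,f(a)-\mathbf 1)\}$. Thus $0\in\overline{O_v}$ if and only if $\mathbf 1\in f(\CC^k)$.
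\end{proof}

\section{Concluding remarks and open problems}\label{sec:future}
For the classes of connected solvable groups in the table of \S\ref{subsec:results}, each of the three orbit problems is now either in P or NP-hard. Outside the solvable case our results are not complete, and we mention three questions.

The first concerns the dependence on $c$. Removing it from Theorem~\ref{thm:main}(1) would put tensor isomorphism, and hence graph isomorphism, in P \cite{GQ}. A running time of the form $f(c)\poly(N)$ has no such evident consequence, and we do not know whether it can be achieved.

The second concerns containment for reductive groups of bounded semisimple rank. The hardness proof above needs a unipotent radical, and the algorithm of \cite{BDMWW} needs a torus. We do not know the complexity even for the product of $\SL_2$ with a torus of unbounded dimension.

Finally, Theorem~\ref{thm:degree} bounds the equations of one orbit at a time. It would be interesting to know whether the field of rational invariants of a unipotent group is always generated in polynomial degree, and whether generators can be computed efficiently, as they can for tori.

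\end{document}
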